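# Exponential-algebraic closedness for two equations

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $T=(\mathbb C^*)^n$, let $V$ be an irreducible closed algebraic subvariety of $\mathbb C^n\times T$, and let $X$ be the Zariski closure of its projection to $\mathbb C^n$. A point of $V$ of the form $(z,e^z)$ is called *exponential*. Zilber ([Zi2]) introduced two conditions on $V$, freeness and rotundity, and conjectured that they force the existence of an exponential point. This is the conjecture of exponential-algebraic closedness. By a theorem of Bays and Kirby ([Ba-Ki]), it implies that the complex exponential field is quasiminimal.

Denote by $c$ the codimension of $V$ in $X\times T$. To find an exponential point is to solve $c$ independent polynomial-exponential equations on $X$. The case of one equation is known, and we are concerned with the next one: does a free and rotund system of two equations always have a solution?

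We show that it does. *If $V$ is free and rotund and $c\le 2$, the points $z$ such that $(z,e^z)\in V$ are Zariski dense in $X$.* Here $n$ is arbitrary, and the fibres of $V\to X$ need not be complete intersections or nondegenerate in any sense. In particular the conjecture holds whenever $\dim X\le 2$. We do not prove it for $c\geq 3$.

The article is organized as follows.

After some reminders (section 1), we solve one equation on a possibly transcendental curve (section 2) and deduce that the solutions of one equation are Zariski dense (section 3).

The other sections deal with two equations on a surface $X$. We prove that a two-dimensional complex cone has real intersections with every tropical fan of codimension two that has a cell transverse to it (section 4). Applied to the cone at infinity of $X$, this produces exponential points (section 5). When transversality fails on every component of that cone, the connectedness of the curve at infinity shows that one of the two equations grows more slowly than the other. We then solve the fast equation on the curve defined by the slow one (section 6).

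The case $\dim X=1$ is due to Mantova and Masser ([Ma-Ma]), and the case $\dim X=n$ to Brownawell and Masser ([Br-Ma], see also [As-Ki-Ma]). Gallinaro ([Ga]), extending work of Zilber ([Zi1]), treated products of a linear space and a subvariety of $T$. See [As-Ga] for a survey. From [Zi1] and [Ga] we take the idea of solving first for the absolute values and then for the arguments. The use of polyhedral geometry for exponential sums goes back to Kazarnovskii ([Ka]). Section 2 starts from Borel's Wronskian argument, section 3 follows the method of Pila and Zannier ([Pi-Za]), and the equidistribution in (5.5) is an elementary instance of the o-minimal flows studied in [Pe-St].

## 1. Exponential points and tropical varieties: reminders and complements

**(1.1)** For $k\in\mathbb Z^n$ we write $kz=\sum k_iz_i$ and $w^k=\prod w_i^{k_i}$. A *lattice* is a subgroup $K\subset\mathbb Z^n$ with torsion-free quotient. The lattice generated by a set is the smallest lattice containing it. We put
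$$T^K=\{w: w^k=1\ \ \forall k\in K\},\qquad T_K=T/T^K,$$
and denote by $z_K$, $w_K$ the images of $z$, $w$ in $\operatorname{Lie}T_K$ and $T_K$. A subscript $K$ on a variety denotes the closure of its image. A *coset* is a translate of a subtorus, and $\mathbb S\subset T$ is the compact torus. Tangent spaces of $T$ are identified with $\mathbb C^n$ by translation.

For a Laurent polynomial $F\neq0$, let $\mathcal A(F)$ be the finite set of nonzero lattices generated by differences of exponents of $F$. Let $K(F)$ be the lattice generated by all these differences. The hypersurface $F=0$ is invariant under $T^A$ if and only if $A\supset K(F)$. Grouping the terms of $F$ into classes modulo a lattice $A'$, one sees that:

**(1.1.1)** If $F$ vanishes on $wT^{A'}$, it vanishes on $wT^A$, where $A\in\mathcal A(F)$ is generated by the differences of exponents that lie in $A'$.

It is convenient to allow a more general base than $X$. Let $B$ be an irreducible affine variety with a regular map $z:B\to\mathbb C^n$, and let $V\subset B\times T$ be irreducible, closed and dominant over $B$. Its exponential points are its points $(x,e^{z(x)})$. We call $V$ *additively free* if $kz$ is nonconstant for every $k\ne0$, and *free* if in addition $w^k$ is nonconstant on $V$ for every $k\neq0$. We call $V$ *rotund* if, for every lattice $K$, its image $V_K$ under $(z_K,w_K)$ has dimension at least $\operatorname{rk}K$.

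**THEOREM (1.1.2)** (Ax). — *Let $f_1,\dots,f_m$ be holomorphic germs, linearly independent over $\mathbb Q$ modulo constants, whose Jacobian matrix has generic rank $r$. Then $\mathbb C(f,e^f)$ has transcendence degree at least $m+r$. In particular, if the $f_i$ are regular functions on $B$, the $e^{f_i}$ are algebraically independent over $\mathbb C(B)$.*

*Proof:* See [Ax], Theorem 3. For the last assertion, add regular functions until $f$ is generically finite. ∎

**THEOREM (1.1.3)** (Kirby). — *$V$ is rotund if and only if the map $we^{-z}:V\to T$ is a submersion on a dense Zariski open set.*

*Proof:* See [Ki], Proposition 6.2 and Remark 6.3. The "if" direction is immediate. ∎

**LEMMA (1.1.4).** — *Suppose that $V$ is free, of codimension $c$ in $B\times T$, with $1\le c\le\dim B$. Let $O\subset V$ be a dense Zariski open set. There are an irreducible $B'\subset B$ of dimension $c$ and a free $V'\subset V$, dominant over $B'$ and of codimension $c$ in $B'\times T$, which meets $O$. If $V$ is rotund, $V'$ can be taken rotund.*

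*Proof:* Take a very general $(x,w)\in O$ and a $B'$ that is smooth at $x$ with very general tangent space. Let $V'$ be the component of $V|_{B'}$ through $(x,w)$. The countably many forms $d(kz)$ and $d(w^k)$ remain nonzero on its tangent space. If $V$ is rotund, the differential of $we^{-z}$ induces a surjection from $T_xB$ onto the $c$-dimensional space $\mathbb C^n/T_wV_x$, and this remains surjective on $T_xB'$. ∎

**THEOREM (1.1.5)** (Gallinaro). — *Let $L\subset\mathbb C^n$ be a linear subspace and $W\subset T$ an irreducible closed subvariety. If $L\times W$ is additively free and rotund, then $e^L$ meets $W$.*

*Proof:* See [Ga], Theorem 8.8. ∎

**COROLLARY (1.1.6).** — *Let $W\subset T$ be nonempty, smooth and locally closed, with $L\oplus T_wW=\mathbb C^n$ for all $w\in W$. Then $\gamma e^L$ meets $W$ for some $\gamma\in\mathbb S$.*

*Proof:* Let $T_0$ be the smallest subtorus whose Lie algebra contains $L$. The map $W\to T/T_0$ is smooth and $\mathbb S$ is Zariski dense, so $\gamma^{-1}W\cap T_0\ne\emptyset$ for some $\gamma\in\mathbb S$. Shrink a component of this intersection to a set $\{h\neq0\}$ in its closure, and embed it in $T_0\times\mathbb C^*$ as the graph of $h$. It is then closed and transverse to $L\oplus\mathbb C$, so (1.1.5) applies. ∎

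**(1.2)** We shall use the following form of Hurwitz's theorem.

**LEMMA (1.2.1).** — *In an open subset of $\mathbb C^q$, let $\mathcal Z_j$ be closed analytic sets of pure dimension $m$ converging to $\mathcal Z$, locally in the Hausdorff sense. Let $f_j\to f$ be holomorphic maps to $\mathbb C^m$. If $a$ is an isolated zero of $f|_{\mathcal Z}$, then for large $j$ the map $f_j|_{\mathcal Z_j}$ has an isolated zero near $a$.*

*Proof:* Choose a small ball around $a$ and $\epsilon>0$ such that, for large $j$, $\|f_j\|>\epsilon$ on the intersection of $\mathcal Z_j$ with its boundary. Inside this ball, $\mathcal Z_j\cap\{\|f_j\|<\epsilon\}$ is nonempty and proper over the ball of radius $\epsilon$. The fibres are compact, hence finite. So the image is analytic of dimension $m$, and is the whole ball. ∎

*Definable* will mean definable in $\mathbb R_{\rm an,exp}$. This structure is o-minimal and has analytic cell decomposition ([Dr-Mi]).

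**THEOREM (1.2.2)** (Habegger and Pila). — *Let $D\subset\mathbb R^n\times\mathbb R^m$ be definable. Suppose that it contains no continuous definable path $(\lambda(r),b(r))$ with $\lambda$ semialgebraic and $b$ nonconstant. Then, for every $\epsilon>0$, only $O(R^\epsilon)$ points $b$ occur in pairs $(\lambda,b)\in D$ with $\lambda\in\mathbb Z^n$ and $\|\lambda\|\le R$.*

*Proof:* See [Ha-Pi], Corollary 7.2. ∎

**THEOREM (1.2.3)** (Bombieri and Pila). — *An irreducible complex plane curve of degree $d\geq2$ has $O_{d,\epsilon}(R^{1/2+\epsilon})$ integer points in any square of side $R\geq1$.*

*Proof:* See [Bo-Pi]. If the curve is not defined over $\mathbb R$, use Bézout's theorem. ∎

**(1.3)** Consider a finite polyhedral complex $\Delta$ of pure codimension two in $\mathbb R^n$. By a *cell* we mean a closed maximal cell $\sigma$. Its direction is denoted by $\langle\sigma\rangle$ and its recession cone by $\operatorname{rec}\sigma$.

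Suppose that each cell carries a real alternating $2$-form $\Omega_\sigma$ with kernel $\langle\sigma\rangle$, given up to sign. For $b\in\bigwedge^2\mathbb C^n$ put
$$\Delta^b=\sum_\sigma\Omega_\sigma(b)\,[\sigma],$$
where $[\sigma]$ is co-oriented by $\Omega_\sigma$. This chain does not depend on the signs. We call $\Delta$ a *tropical cycle* if every $\Delta^b$ is closed, and a *tropical fan* if moreover its cells are cones. The star of a tropical cycle at a point is a tropical fan. So is the limit of $\Delta/\lambda$ as $\lambda\to\infty$, the *recession fan*. Its support is the union of those $\operatorname{rec}\sigma$ that have codimension two.

Let $W\subset T$ be of pure codimension two over a field with a discrete valuation $\operatorname{val}$ and a chosen uniformizer. Write the Chow form of its closure in $\mathbb P^n$ as $\sum_m\Phi_m$, with $m\in\mathbb Z^n$ and $\Phi_m\ne0$, in such a way that the Chow form of $g^{-1}W$ is $\sum g^m\Phi_m$.

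**THEOREM (1.3.1).** — *The closure of the set of vectors $-\operatorname{val}(w)$, for $w$ a geometric point of $W$, supports a tropical cycle $\Delta$ with the following properties.*

(i) *The set $S_\sigma$ of those $m$ that maximize $m\xi-\operatorname{val}\Phi_m$ is constant for $\xi$ in the interior of a cell $\sigma$. The sum of the leading coefficients of the $\Phi_m$, $m\in S_\sigma$, is the Chow form of a cycle which geometrically contains a coset with tangent space $\langle\sigma\rangle_{\mathbb C}$.*

(ii) *The support of the recession fan is the tropical variety of $W$ for the trivial valuation.*

*Proof:* See [Ma-St], §§3.3–3.5, and [Ka-St-Ze] for the Chow forms of initial degenerations. One takes $\Omega_\sigma=m_\sigma\,k_1\wedge k_2$, where $m_\sigma$ is the multiplicity and $k_1,k_2$ is a basis of the lattice orthogonal to $\sigma$. That the $\Delta^b$ are closed is then the balancing condition. ∎

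**LEMMA (1.3.2).** — *Let $W\subset T$ be a complex variety of pure dimension $m$, and let $L$ be complementary to $T_wW$ at some smooth point. Then $L$ is complementary to the complex span of some cone of the tropical variety of $W$.*

*Proof:* Let $\eta$ be an invariant $m$-form on $T$ with kernel $L$. Choose a normal crossings compactification of the smooth locus $W^\circ$. The form $\eta|_{W^\circ}$ is nonzero and logarithmic, so its cohomology class is nonzero ([De], 3.2). This class comes from $H^m(T)$, which is pure of weight $2m$. By strictness, its image in $\operatorname{Gr}^W_{2m}$ is nonzero.

Hence $\eta$ has a nonzero residue at a point where $m$ boundary divisors meet. This residue is $\pm\eta(\nu_1,\dots,\nu_m)$, where $\nu_i$ is the vector of pole orders of $w$ along the $i$-th divisor. The cone spanned by the $\nu_i$ lies in the tropical variety. ∎

## 2. One equation on an analytic curve

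**(2.1)** Let $\mathcal C\subset\mathbb C^q$ be a closed irreducible analytic curve. Denote the coordinates by $y$, and the first $n$ of them by $z$. We make two assumptions.

(a) $\log\|y\|=o(\|z\|)$ as $y\to\infty$ on $\mathcal C$. In particular $z$ is proper on $\mathcal C$.

(b) $\mathcal C$ is tangent to a rational vector field $D$ with $Dz_1=1$, whose denominator does not vanish identically on $\mathcal C$.

Let $P\subset\mathbb Z^n$ be a finite set whose affine span is $\mathbb R^n$, and let
$$G=\sum_{k\in P}a_k(y)e^{kz},$$
where the $a_k$ are polynomials and the terms are linearly independent over $\mathbb C$ as functions on $\mathcal C$.

**PROPOSITION (2.1.1).** — *Let $h$ be a polynomial that does not vanish identically on $\mathcal C$. The number of points of $\mathcal C$ with $G=0$, $h\neq0$ and $\|z\|\le R$ is not $O(R^{2/3})$.*

*Proof:* Write $D^jG=\sum_k a_{jk}e^{kz}$ for $0\le j<|P|$. By the Wronskian criterion, the rational function $\det(a_{jk})$ is not identically zero on $\mathcal C$. We may multiply $h$ by its numerator and by the denominator of $D$. Put
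$$Q=2+\|y\|+|h|^{-1},\qquad u=\max_{k\in P}\operatorname{Re}kz.$$
For a large constant $M$, the following hold at every $y\in\mathcal C$ with $h(y)\ne0$.

- By Cramer's rule, $\max_j|D^jG(y)|\geq Q(y)^{-M}e^{u(y)}$.
- The integral curve of $D$ through $y$ exists for complex times $|t|\le Q(y)^{-M}$ and lies in $\mathcal C$. Along it $h\neq0$, $z$ moves by at most $1$, and $|G|\le Q(y)^Me^{u(y)}$.

Suppose that the proposition is false. Enumerate the zeros in question as $y_1,y_2,\dots$ by increasing $\|z\|$, and put
$$\pi_R=\prod_{\|z(y_i)\|\le R+1}\frac{z_1-z_1(y_i)}{3R}.$$
Let $\|z(y)\|\le R$ and $h\pi_R(y)\ne0$. Each factor of $\pi_R(y)$ has modulus at most $1$. So $G$ has no zero on the integral curve for $|t|<\varrho=Q^{-M}|\pi_R(y)|$. Harnack's inequality on the disc of radius $\varrho/3$, followed by Cauchy's inequality, gives
$$|D^jG(y)|\le C\varrho^{-j}\bigl(Q^Me^u|G(y)|\bigr)^{1/2}.$$
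Hence $|G|\geq Q^{-M'}|\pi_R|^{M'}e^u$ for an integer $M'$ independent of $R$.

Let $\bar k$ be the barycentre of $P$. There is $\kappa>0$ such that $u-\operatorname{Re}\bar kz\geq2\kappa\|\operatorname{Re}z\|$. Consider the meromorphic function
$$g_R=\frac{(h\pi_R)^{M'}}{G}\exp\Bigl(\bar kz+\frac\kappa R\sum_i z_i^2\Bigr)$$
on the normalization of $\mathcal C$. Since $|h|Q$ is bounded by a power of $2+\|y\|$, it has no pole in the compact set $\|z\|\le R$. For $\|z\|=R$ we have
$$\frac1R\operatorname{Re}\sum_i z_i^2=\frac{2\|\operatorname{Re}z\|^2}{R}-R\le2\|\operatorname{Re}z\|-R.$$
So $\log|g_R|\le-\kappa R+o(R)$ there, by (a). By the maximum principle the same bound holds at any fixed point $y_0$.

Choose $y_0$ with $hG(y_0)\neq0$ and $\inf_i i^2|z_1(y_0)-z_1(y_i)|>0$; almost every point will do. Then $\log|g_R(y_0)|\geq-CR^{2/3}\log R$, a contradiction. ∎

**(2.2)** For algebraic curves we obtain the theorem of Mantova and Masser, with a count.

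**COROLLARY (2.2.1).** — *Let $B$ be a curve and let $F=\sum_{k\in P}a_kw^k$, with $a_k\in\mathbb C(B)^*$ and $|P|\geq2$. Suppose that $(k-k')z$ is nonconstant for $k\ne k'$ in $P$, and put $K=K(F)$. The number of zeros of $F(x,e^{z(x)})$ with $\|z_K\|\le R$ is finite and is not $O(R^{2/3})$.*

*Proof:* Divide by a monomial, so that $P\subset K$. Take for $\mathcal C$ the complement of the poles of $z_K$ in the smooth projective model of $B$, and clear denominators. Condition (a) holds for $z_K$ because this map is finite on $\mathcal C$, and (b) is clear. The terms are independent by (1.1.2). ∎

## 3. Density of the solutions of one equation

**(3.1)** The purpose of this section is the following result.

**THEOREM (3.1.1).** — *If $V$ is a free hypersurface in $B\times T$, its exponential points are Zariski dense in $V$.*

We first bound the solutions of an overdetermined system.

**LEMMA (3.1.2).** — *Let $B$ be a curve on which $kz$ is nonconstant for all $k\neq0$. Let $H\subset B\times T$ be closed of dimension less than $n$, let $H^\circ\subset H$ be constructible, and let $A$ be a lattice. Suppose that $w_A$ is constant on every coset $C$ such that some $\{x\}\times C$ lies in $H$ and meets $H^\circ$. Then, for every $\epsilon>0$, $w_A$ takes $O(R^\epsilon)$ values on the exponential points of $H^\circ$ with $\|z\|\le R$.*

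*Proof:* Let $\operatorname{Log}$ be the branch of the logarithm with imaginary parts in $[0,2\pi)$. We apply (1.2.2) to the set of pairs $(\lambda,w_A)$, where $\lambda\in\mathbb R^n$, $(x,w)\in H^\circ$ and
$$z(x)-\operatorname{Log}w=2\pi i\lambda.$$
Suppose that this set contains a path of the forbidden kind. By definable choice, part of it lifts to an analytic arc $(x,w,\lambda)$ on which $w_A$ is nonconstant and $\mathbb C(\lambda)$ has transcendence degree at most $1$.

Let $A'$ be the lattice of those $k$ for which $w^k$ is constant on the arc. Theorem (1.1.2), applied to $\operatorname{Log}w$, gives
$$\operatorname{trdeg}\mathbb C(x,w,\lambda)\geq n-\operatorname{rk}A'+1.$$
The left side is at most $\dim H+1\le n$, so $A'$ contains some $k\ne0$. Then $kz(x)-2\pi ik\lambda$ is constant, so $x$ is algebraic over $\mathbb C(\lambda)$. The inequality now says that $w$ is a generic point, over $\mathbb C(x,\lambda)$, of its coset $C=wT^{A'}$. Hence $\{x\}\times C\subset H$ along the arc. This is impossible, since $w_A$ is nonconstant on $C$. ∎

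*Proof of the theorem:* By (1.1.4) we may assume that $B$ is a curve. After shrinking $B$, $V$ is defined by a Laurent polynomial $F$ whose coefficients are units. Put $K=K(F)$, and let $H\subsetneq V$ be closed. By (2.2.1) it suffices to show that $H$ has $O(R^{2/3})$ exponential points with $\|z_K\|\le R$. The zeros of $F(x,e^z)$ accumulate only at the poles of $z_K$, so these points satisfy $\|z\|=R^{O(1)}$.

For each of them choose a maximal coset $wT^A\subset V_x$. By (1.1.1), $A\in\mathcal A(F)$, so we may fix $A$. We claim that $w_A$ takes $O(R^\epsilon)$ values. If $A=K$, apply the lemma to $H$. If $A\ne K$, apply it in $B\times T_A$ to
$$\{(x,w_A): wT^A\subset V_x\},$$
which has dimension less than $\operatorname{rk}A$ because $V$ is irreducible and not invariant under $T^A$. In both cases take for $H^\circ$ the locus where $wT^A$ is a maximal coset of $V_x$. It is constructible because $\mathcal A(F)$ is finite.

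It remains to count the points with a given value of $w_A$. If $\operatorname{rk}A=1$, the corresponding coset lies in only finitely many $V_x$, since $V$ is free. The number of these $x$ is then bounded uniformly.

If $\operatorname{rk}A\geq2$, take independent $k_1,k_2\in A$. The map $(k_1z,k_2z)$ has finite fibres and sends our points into a translate of $(2\pi i\mathbb Z)^2$. If its image is a line, the direction of that line is irrational, and it contains at most one point of the translate. Otherwise (1.2.3) gives $O(R^{1/2+\epsilon})$ points. The total is $O(R^{1/2+2\epsilon})$. ∎

## 4. Complex cones and tropical fans

**(4.1)** Let $\Sigma$ be a tropical fan in $\mathbb R^n$. For a cell $\sigma$, denote by $y_\sigma$ the image of $y\in\mathbb C^n$ in $\mathbb C^n/\langle\sigma\rangle_{\mathbb C}\cong\mathbb C^2$.

Let $v(s)$ be a holomorphic map from a disc to $\mathbb C^n$. We call $\sigma$ *dominant* if $\Omega_\sigma(v,v')\not\equiv0$. This means that $v_\sigma$ does not stay in a fixed complex line through $0$. A *contact* at $s$ is a nonzero $y\in\mathbb Cv(s)$ such that $\operatorname{Re}y$ lies in a dominant cell. These notions depend only on the family of lines $\mathbb Cv(s)$. They therefore make sense for an irreducible curve $\Gamma\subset\mathbb P^{n-1}$.

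**THEOREM (4.1.1).** — *If some cell is dominant for $\Gamma$, there are contacts at infinitely many points of $\Gamma$.*

The proof uses two local lemmas. In both, $v$ is a germ at $s=0$ with $v(0)\ne0$, and *we assume that there is no contact at any small $s\neq0$*.

**LEMMA (4.1.2).** — *Let $0\ne y\in\mathbb Cv(0)$. If $\operatorname{Re}y$ lies in a dominant cell $\sigma_0$, then $\operatorname{Im}y\in\langle\sigma_0\rangle$.*

*Proof:* We may assume that $v(0)=y$. Put $d=\operatorname{Im}y$ and suppose that $d\notin\langle\sigma_0\rangle$. We shall find contacts close to $y$, so we may replace $\Sigma$ by its star at $\operatorname{Re}y$.

The linear form $k_\sigma=\Omega_\sigma(d,\cdot)$ vanishes on $y$. It is nonzero exactly when $d\notin\langle\sigma\rangle$. In that case $\sigma$ is dominant if and only if $k_\sigma v\not\equiv0$.

For a general path $\gamma$ in $\mathbb R^n$, form the sum of the $\operatorname{sign}(k_\sigma\dot\gamma)\,k_\sigma$ over the intersections of the strip $\gamma+\mathbb Rd$ with the cells. Its value on a vector $q$ is the intersection number of the strip with $\Sigma^{d\wedge q}$, so it depends only on the ends of $\gamma$. Fixing one end, we obtain a piecewise constant field of linear forms. Its jumps are conormal to the walls and increase the slope. It is therefore the differential of a convex function $\max_il_i$, where each $l_i$ is a sum of forms $\pm k_\sigma$. The functions $l_iv$ vanish at $0$. They are not all equal, since $k_{\sigma_0}v\not\equiv0$.

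Consider the nonzero functions among the $k_\sigma v$ and the $(l_i-l_j)v$. Call an angle $\phi$ general if each of their leading terms has nonzero real part at $s=e^{i\phi}$. Along a general ray, near $0$, a single one of the distinct functions $l_iv$ has the largest real part. The real part of each leading term changes sign as $\phi$ varies. So there are general angles $\phi_1,\phi_2$ giving two different functions, say $l_1v$ and $l_2v$. Choose $q=v(s_0)$ with $l_1q\neq l_2q$. The cells in the support of $\Sigma^{d\wedge q}$ satisfy $k_\sigma q\neq0$, so they are dominant.

Take $\epsilon>0$ small, then $r>0$ small, and consider the rectangle
$$(\vartheta,\phi)\longmapsto\operatorname{Re}\bigl((1+i\vartheta)v(re^{i\phi})\bigr),\qquad|\vartheta|\le\epsilon,\quad\phi_1\le\phi\le\phi_2.$$
Its boundary misses $\langle\sigma\rangle$ for every $\sigma$ in that support. Indeed, the sides $\vartheta=\pm\epsilon$ are within $O(r)$ of $\operatorname{Re}y\mp\epsilon d$, and $k_\sigma$ does not vanish on the other two sides. The same is true during the linear homotopy to the rectangle $\operatorname{Re}v(re^{i\phi})-\vartheta d$.

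The intersection number with $\Sigma^{d\wedge q}$ is thus $\pm(l_2q-l_1q)\ne0$. So there is a contact with $|s|=r$, contrary to our assumption. ∎

**LEMMA (4.1.3).** — *Let $\sigma$ be dominant and $a\in\mathbb R^n$. Let $y_j\in\mathbb Cv(s_j)$, with $0\ne s_j\to0$ and $\operatorname{Re}y_j\in a+\sigma$. Then the sequence $(y_j)_\sigma$ is bounded.*

*Proof:* We argue by induction on $n$. Suppose that $(y_j)_\sigma\to\infty$ and $y_j/\|y_j\|\to y$. Then $y\in\mathbb Cv(0)$ and $\operatorname{Re}y\in\sigma$. Put $P=\operatorname{Re}(\mathbb Cv(0))$. By (4.1.2), a dominant cell that contains the real part of a nonzero vector of $\mathbb Cv(0)$ has $P$ in its direction.

If $\dim P=1$, then $0$ is such a real part, so this applies to all dominant cells, and we put $\mathcal U=\mathbb R^n$. If $\dim P=2$, we put
$$\mathcal U=\{p+p': p\in P,\ p'\perp P,\ \|p'\|<\epsilon\|p\|\},$$
with $\epsilon$ so small that every cell meeting $\mathcal U$ meets $P-\{0\}$. In both cases $\mathcal U\to\mathbb R^n/P$ has connected fibres. Moreover $\mathcal U$ contains the real parts of the nonzero vectors of $\mathbb Cv(s)$ for small $s$, and contains $\operatorname{Re}y_j-a$ for large $j$.

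For general $s_0$ and $b=v(s_0)\wedge v'(s_0)$, the support of $\Sigma^b$ is the union of the dominant cells. In $\mathcal U$ this closed chain has all its cells parallel to $P$, so it is locally invariant under translation by $P$. Its support in $\mathcal U$ is therefore the inverse image of a cone in $\mathbb R^n/P$.

The star of $\Sigma$ at a general point of $P$ is invariant under $P$. Its quotient is a tropical fan $\overline\Sigma$ in $\mathbb R^n/P$. The cone just found is the union of the cells of $\overline\Sigma$ that are dominant for $\bar v=v\bmod P_{\mathbb C}$. A contact for $\bar v$ at a small $s\neq0$ would thus be one for $v$, so there is none.

The images of the $\operatorname{Re}y_j-a$ lie in cells of $\overline\Sigma$ of direction $\langle\sigma\rangle/P$. After dividing $\bar v$ by a power of $s$, the induction hypothesis shows that $(y_j)_\sigma$ is bounded, a contradiction. ∎

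*Proof of the theorem:* Replace $\Gamma$ by its normalization, and suppose that all contacts occur over a finite set $S$. Let $Y^\circ$ be the tautological line bundle over $\Gamma-S$ with its zero section removed. Enlarge $S$ so that $y\mapsto y_\sigma$ is étale on $Y^\circ$ for every dominant $\sigma$. For such $\sigma$ put
$$M_\sigma=\{y\in Y^\circ:\operatorname{Re}y\in a+\sigma\}.$$
There is a nonempty open set of $a\in\mathbb R^n$ for which some $M_\sigma$ is nonempty. We take $a$ general in this set. Then $\operatorname{Re}:Y^\circ\to\mathbb R^n$ is transverse to all faces of $a+\Sigma$, so the $M_\sigma$ are surfaces with corners. They are proper over $\Gamma-S$, because there is no contact there and $a\notin\langle\sigma\rangle$.

Orient $M_\sigma$ by the complex orientation of $Y^\circ$ and the co-orientation of $\sigma$. Choose real linear coordinates $\zeta_1,\zeta_2$ modulo $\langle\sigma\rangle$ with $\Omega_\sigma=d\zeta_1\wedge d\zeta_2$. They are local holomorphic coordinates on $Y^\circ$, in which $M_\sigma$ is a piece of $a_\sigma+i\mathbb R^2$. So $\Omega_\sigma$ is an area form on $M_\sigma$, with a sign that does not depend on $\sigma$.

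We have $2\Omega_\sigma=d\alpha_\sigma$, where $\alpha_\sigma=\Omega_\sigma(y,dy)$. Remove the discs of radius $\epsilon$ around the points of $S$, apply Stokes' formula to each $M_\sigma$, and add. The terms coming from faces of $\Sigma$ cancel. Indeed $\Sigma^b$ is closed for $b=y\wedge\dot y$, and $\Omega_\sigma(b)=0$ if $\sigma$ is not dominant.

Consider the terms over the circle around $p\in S$. By (4.1.3), $y_\sigma$ stays bounded on $M_\sigma$ near $p$. Its limit values have real part $a_\sigma$ and lie on the complex line $\lim_{s\to p}\mathbb Cv_\sigma(s)$. Since $a$ is general, there is at most one such value. The images of the boundary curves under $y_\sigma$ are semialgebraic of bounded degree and shrink to a point, so their lengths tend to $0$.

Hence $\sum_\sigma\int_{M_\sigma}\Omega_\sigma=0$, which is absurd. ∎

## 5. Exponential points near a transverse branch at infinity

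**(5.1)** In this section $X\subset\mathbb C^n$ is a surface, and $V$ is additively free of codimension two in $X\times T$. For a lattice $K$, let $V^{(K)}$ be the closure of the image of $V$ in $X\times T_K$, and let $c(K)\in\{0,1,2\}$ be its codimension. The function $c$ is nondecreasing. Let $\partial X\subset\mathbb P^{n-1}$ be the part at infinity of the closure of $X$ in $\mathbb P^n$.

**THEOREM (5.1.1).** — *Let $Y\subset\mathbb C^n$ be the cone over an irreducible component $\Gamma$ of $\partial X$. Suppose that $\dim Y_K\geq c(K)$ for every $K$. Then the exponential points of $V$ have Zariski dense projection to $X$.*

The proof occupies the rest of the section.

**(5.2)** Let $E$ be a prime divisor over $\Gamma$ in the normalization of the closure of $X$. Let $\tau\in\mathbb C(X)$ vanish to order one along $E$, and put $\ell=-\log|\tau|$.

Let $K$ be the lattice of those $k$ for which $kz$ has no pole along $E$. Choose a splitting $T=T_K\times T'$, and write $z=(z_K,z')$. We have $Y_K=0$, so $c(K)=0$. Thus $V$ dominates $U=X\times T_K$, and its generic fibre has pure codimension two in $T'$.

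Put $u(x)=(x,e^{z_K(x)})$. For $0\ne f\in\mathbb C(U)$, the function $f\circ u$ is meromorphic near a dense Zariski open subset of $E$, and nonzero by (1.1.2). Its order along $E$ defines a discrete valuation on $\mathbb C(U)$. Let $\Delta$ be the tropical cycle of the generic fibre for this valuation, $\Sigma$ its recession fan, and $\sum\Phi_m$ the Chow form of that fibre. Put $a_m=\operatorname{val}\Phi_m$.

Fix a curve in $X$ that we wish to avoid. For $p\in E$ outside a countable set, the following conditions hold.

(a) The point $p$ is not in the closure of that curve. There are local coordinates $(\tau,s)$ at $p$ in which
$$z'=\tau^{-N}\bigl(v(s)+\tau g(\tau,s)\bigr),$$
with $g$ holomorphic and $v(p),v'(p)$ independent. These two vectors span a tangent plane $L$ of $Y$.

(b) For $x\in X$ near $p$, the form $\sum\Phi_m(u(x))$ is the Chow form of the closure of the fibre $V_{u(x)}$. As $x\to p$ we have $\Phi_m(u(x))=\tau^{a_m}(\Phi_m^0+o(1))$, with $\Phi^0_m\ne0$.

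(c) For each cell $\sigma$ of $\Delta$, the form $\sum_{m\in S_\sigma}\Phi_m^0$ is the Chow form of a cycle $Z_\sigma$ containing a coset with tangent space $\langle\sigma\rangle_{\mathbb C}$.

(d) For each character $k\neq0$ of $T'$, the function $kz'$ is the product of a unit at $p$ and a negative power of $\tau$.

Condition (c) follows from (1.3.1)(i), since it is a constructible condition on the Chow form. We call such points $p$ *admissible*.

**(5.3)** We first solve the equations at the tropical level.

**LEMMA (5.3.1).** — *There are an admissible $p$ and a cell $\sigma$ of $\Delta$, with $\langle\sigma\rangle_{\mathbb C}$ complementary to $L$, such that $p$ lies in the closure of*
$$\{x\in X:\operatorname{Re}z'(x)\in\ell(x)\,\sigma\}.$$

*Proof:* Let $W$ be a component of a very general fibre of $V\to X$. By hypothesis $Y\times W$ is rotund. By (1.1.3), general tangent spaces of $Y$ and $W$ are complementary. Since $Y\subset\operatorname{Lie}T'$, the same holds in $T'$ for $Y$ and a very general fibre of $V\to U$. The tropical variety of such a fibre is that of the generic fibre for the trivial valuation. So, by (1.3.1)(ii) and (1.3.2), $\Sigma$ has a dominant cell.

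By (4.1.1) there is a cell $\sigma_0$ of $\Delta$ with $\Omega_{\sigma_0}(v,v')\not\equiv0$ such that the semialgebraic set
$$\mathcal K=\{(t,s): t\neq0,\ \operatorname{Re}(tv(s))\in\operatorname{rec}\sigma_0\}$$
has infinite image in $E$. Discard the finitely many $s$ where $(tv)_{\sigma_0}$ is not defined and étale. Then $\mathcal K$ lies in a totally real surface and is stable under positive scaling of $t$. So it has dimension two, and each of its two-dimensional pieces has uncountable image in $E$.

Stratify $\mathcal K$ compatibly with all the conditions $\operatorname{Re}(tv)\in\operatorname{rec}\sigma$. Choose a point of a two-dimensional stratum over an admissible $p$, and let $y\in Y$ be its image. Let $\Pi\subset L$ be the tangent plane of the stratum, and let $\zeta_1,\zeta_2$ be a real basis of $i\Pi$. This is a complex basis of $L$. Put $b=\zeta_1\wedge\zeta_2$. The support of $\Delta^b$ then consists of the cells complementary to $L$.

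If $\operatorname{Re}y\in\operatorname{rec}\sigma$, then $\operatorname{Re}\Pi\subset\langle\sigma\rangle$, that is, $\operatorname{Im}\zeta_1,\operatorname{Im}\zeta_2\in\langle\sigma\rangle$. Hence
$$\Omega_\sigma(b)=\Omega_\sigma(\operatorname{Re}\zeta_1,\operatorname{Re}\zeta_2).\tag{5.3.2}$$
For these cells, $\sigma/\lambda$ is within $O(1/\lambda)$ of $\langle\sigma\rangle$ as $\lambda\to\infty$. For the other cells, $\sigma/\lambda$ eventually misses a fixed neighbourhood of $\operatorname{Re}y$.

Take a small real disc in $Y$,
$$\beta(a)=t(a)v(s(a))=y+a_1\zeta_1+a_2\zeta_2+O(\|a\|^2),\qquad a\in\mathbb R^2,\ \|a\|\le\eta.$$
Let $x_R(a)\in X$ have coordinates $\tau=(Rt(a))^{-1/N}$ and $s=s(a)$, and put $\lambda=NR/\log R$. As $R\to\infty$, the maps
$$f_R(a)=\frac{\operatorname{Re}z'(x_R(a))}{\lambda\,\ell(x_R(a))}$$
converge uniformly to $\operatorname{Re}\beta$.

Let $\eta$ be small, $R$ large, and $\xi$ close enough to $\operatorname{Re}y$. By (5.3.2), the linear homotopy from $f_R$ to the affine disc $\xi+a_1\operatorname{Re}\zeta_1+a_2\operatorname{Re}\zeta_2$ keeps the boundary circle off the support of $\Delta^b/\lambda$. Take $\xi$ general and such that this affine disc meets $\sigma_0/\lambda$. By (5.3.2) again, each cell $\sigma/\lambda$ that it meets contributes $|\Omega_\sigma(b)|$ to the intersection number with $\Delta^b/\lambda$. This number is therefore positive, and $f_R$ meets the support of $\Delta^b/\lambda$. Let $\eta\to0$ and $R\to\infty$ to conclude. ∎

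**(5.4)** By curve selection, the set in (5.3.1) contains a definable curve $x(r)$ tending to $p$. We parametrize it by $r=1/|\tau|$. Let $Z(r)$ be the closure of $e^{-\operatorname{Re}z'}V_{u(x)}$ at $x=x(r)$. Its Chow form is
$$\sum_me^{m\operatorname{Re}z'}\tau^{a_m}\bigl(\Phi_m^0+o(1)\bigr).\tag{5.4.1}$$
By definability, $Z(r)$ converges to a cycle $Z$ as $r\to\infty$.

**LEMMA (5.4.2).** — *There is a point $\gamma$ of the compact torus of $T'$ such that $\{\zeta\in L:\gamma e^\zeta\in Z\}$ has an isolated point.*

*Proof:* Fix a large $M$. For large $r$ there is a vector $\delta(r)$, bounded in terms of $M$, such that $\operatorname{Re}z'+\delta$ lies in $\ell\sigma$ at distance at least $M$ from its boundary.

In the Chow form of $e^{-\delta}Z(r)$, the scalar factors $e^{m(\operatorname{Re}z'+\delta)}\tau^{a_m}$ with $m\in S_\sigma$ all have the same modulus. Their arguments are given by an affine function of $m$, because $a_m$ is. The other factors are smaller by a factor at most $e^{-\kappa M}$, where $\kappa>0$ depends only on $\Delta$ and the $a_m$.

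Let $r\to\infty$ along a subsequence, and then let $M\to\infty$. We find that a sequence of translates of $Z$ converges to a translate of $Z_\sigma$. By (c) and (1.2.1), some translate of $e^L$ then has an isolated intersection with $Z$. So some component of $Z\cap T'$ is transverse to $L$ at its general point. Apply (1.1.6) to the smooth transverse locus of that component, with the other components removed. ∎

**(5.5)** It remains to adjust the arguments. Let $A$ be the lattice of characters $k$ of $T'$ such that $\operatorname{Re}kz'=O(\ell)$ along the curve. If two indices $m,m'$ survive in the limit of (5.4.1), then $m-m'\in A$. So $Z$ is invariant under $T'^A$.

Let $0\ne k\in A$, and put $f(r)=\operatorname{Im}kz'(x(r))$. By (d), $|f(r)|/r$ is bounded away from $0$ for large $r$. Since $f$ is definable, $f'$ is eventually monotone and bounded away from $0$. Integration by parts shows that $\int^R e^{if(r)}dr$ is bounded. By Weyl's criterion, $e^{i\operatorname{Im}z'_A(x(r))}$ is equidistributed in the compact torus of $T'_A$. We can therefore choose $x_j=x(r_j)\to p$ such that
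$$e^{i\operatorname{Im}z'(x_j)}\longrightarrow\gamma'\in\gamma T'^A.$$
By the invariance of $Z$, Lemma (5.4.2) also holds for $\gamma'$.

Put $t=\tau^{-N}$. For $\zeta$ in a bounded subset of $\mathbb C^2$, let $x_j(\zeta)$ be obtained from $x_j$ by replacing $(t,s)$ with $(t+\zeta_1,s+\zeta_2/t)$. By (a),
$$z'(x_j(\zeta))=z'(x_j)+\zeta_1v(p)+\zeta_2v'(p)+o(1).$$
Also $\tau(x_j(\zeta))/\tau(x_j)\to1$. So, by (b), the analytic sets
$$\mathcal Z_j=\{(\zeta,w): e^{\operatorname{Re}z'(x_j)}w\in V_{u(x_j(\zeta))}\},$$
which have pure dimension $\dim T'$, converge to $\mathbb C^2\times(Z\cap T')$. The maps
$$w-e^{z'(x_j(\zeta))-\operatorname{Re}z'(x_j)}$$
converge to $w-\gamma'e^{\zeta_1v(p)+\zeta_2v'(p)}$. By (1.2.1) they have zeros on $\mathcal Z_j$ for large $j$.

Such a zero is a point $x$ near $p$ with $e^{z'(x)}\in V_{u(x)}$. It gives an exponential point of $V$ that does not lie over the curve fixed in (5.2). This proves (5.1.1). ∎

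## 6. Systems of two equations

**(6.1)** We can now prove the result announced in the introduction.

**THEOREM (6.1.1).** — *Let $V\subset\mathbb C^n\times T$ be irreducible, closed, free and rotund, and let $X$ be the closure of its projection to $\mathbb C^n$. If $V$ has codimension at most two in $X\times T$, the set of $z$ such that $(z,e^z)\in V$ is Zariski dense in $X$.*

**COROLLARY (6.1.2).** — *Zilber's conjecture holds, for every $n$, for the varieties whose projection to $\mathbb C^n$ has dimension at most two.*

*Proof of the corollary:* Rotundity gives $\dim V\geq n$, so the codimension of $V$ in $X\times T$ is at most $\dim X$. ∎

*Proof of the theorem:* Codimension $0$ is trivial, and codimension $1$ is covered by (3.1.1). In codimension $2$, Lemma (1.1.4) allows us to assume that $\dim X=2$, so that $\dim V=n$. We use the notation of (5.1) and argue by induction on $n$. Fix a dense Zariski open set $X^\circ\subset X$; we must find an exponential point over it. We distinguish three cases.

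**(6.2)** *Suppose that $\dim X_K=1$ and $\dim V_K=\operatorname{rk}K$ for some $K$.*

Enlarge $K$ to contain every $k$ for which $kz$ is algebraic over $\mathbb C(X_K)$. Each new character raises $\dim V_K$ by at most one, so by rotundity both equalities persist. Split $T=T_K\times T'$.

By (3.1.1), the exponential points of the hypersurface $V_K\subset X_K\times T_K$ are Zariski dense. Over a sufficiently general one, the fibre of $V\to V_K$ has pure dimension $\dim T'$, and has a component $Z$ whose projection meets $X^\circ$. If this projection is a point, then $Z$ is the product of that point and $T'$, and contains an exponential point.

Otherwise the projection is dense in a curve $C$ contained in a fibre of $X\to X_K$, and $Z$ is a hypersurface in $C\times T'$. Its equation over $\mathbb C(C)$ divides a nonzero specialization of one of the equations of $V$. So the differences of its exponents lie in a finite set that is independent of the point chosen.

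For each nonzero $k$ in this finite set, $kz$ is transcendental over $\mathbb C(X_K)$. By shrinking $X^\circ$ beforehand, we may therefore assume that $kz$ is nonconstant on $C$. Then (2.2.1) gives infinitely many exponential points on $Z$, almost all of them over $X^\circ$.

**(6.3)** *Suppose that we are not in case (6.2), and that $c(K)=2$ for some $K\neq\mathbb Z^n$.*

Then $V$ is the inverse image of $V^{(K)}$, and $\dim V_K=\operatorname{rk}K$. Hence $\dim X_K=2$. The variety $V_K$ is free and rotund, so the induction hypothesis applies to it. Over a dense open subset of $X_K$, the map $X\to X_K$ is finite and has its fibres in $X^\circ$. There the map $V^{(K)}\to V_K$ is surjective, and the exponential points of $V_K$ lift to $V$.

**(6.4)** *Suppose that we are in neither of these cases.*

For a nonempty subset $S\subset\partial X$, let $K_S$ be the lattice of those $k$ for which the linear form $kz$ vanishes on $S$. It is not $\mathbb Z^n$, so $c(K_S)\le1$. If $c(K_\Gamma)=0$ for some component $\Gamma$ of $\partial X$, the hypothesis of (5.1.1) holds, and we are done.

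Assume then that $c(K_\Gamma)=1$ for every component. When $c(K)=1$, the hypersurface $V^{(K)}$ has an equation $F$ over $\mathbb C(X)$, and $K(F)$ is the smallest sublattice of $K$ on which $c=1$. If $p\in\Gamma$, then $K_\Gamma\subset K_p$, so these two lattices have the same smallest sublattice. The curve $\partial X$ is connected, being a hyperplane section of an irreducible projective surface. So this sublattice does not depend on $\Gamma$. We have found a lattice $K$ with
$$c(K)=1,\qquad\|z_K\|=o(\|z\|)\ \text{ on }X.\tag{6.4.1}$$

Let $F$ be the equation of $V^{(K)}$. Shrink $X^\circ$ so that $F$ defines $V^{(K)}$ over it and has unit coefficients there.

**LEMMA (6.4.2).** — *The set of exponential points of $V^{(K)}$ contains a closed irreducible analytic curve $\mathcal C$ on which $kz$ is nonconstant for every $0\ne k\in\mathbb Z^n$.*

*Proof:* For $A\in\mathcal A(F)$, let $H_A$ be the set of $(x,w)\in V^{(K)}$ with the following property: there is an algebraic curve $C\subset X$ through $x$, on which $z_A$ is constant, such that $C\times wT_K^A\subset V^{(K)}$.

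This set is not Zariski dense. If $\dim X_A=2$, this is because $C$ is contracted by a generically finite map. If $\dim X_A=1$, then $\dim V_A>\operatorname{rk}A$, since we are not in case (6.2). But at a point of $H_A$ the fibre of $V^{(K)}\to V_A$ has dimension at least $\dim V^{(K)}-\operatorname{rk}A$, which exceeds the generic fibre dimension.

By (3.1.1), $V^{(K)}$ has an exponential point $(x,w)$ over $X^\circ$ outside all the $H_A$. Let $\mathcal C$ be an irreducible component, through this point, of the analytic set of exponential points. Its dimension is at least $\dim V^{(K)}-\operatorname{rk}K=1$, and it is not $2$, by (1.1.2).

Suppose that $kz$ is constant on $\mathcal C$ for some $k\ne0$. Then $\mathcal C$ is a graph over an algebraic curve $C\subset X$. Let $A'$ be the lattice of those $k\in K$ for which $kz$ is constant on $C$. By (1.1.2), $C\times wT_K^{A'}\subset V^{(K)}$. By (1.1.1), $(x,w)$ then lies in some $H_A$, a contradiction. ∎

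Split $T=T_K\times T'$ and write $z=(z_K,z')$. By the lemma and (1.1.2), the functions $z,e^z$ on $\mathcal C$ have transcendence degree at least $n+1=\dim(V^{(K)}\times T')$. So $\mathcal C$ is Zariski dense in $V^{(K)}$, and the coordinates of $e^{z'}$ are algebraically independent over $\mathbb C(V^{(K)})$.

The variety $V$ is a hypersurface in $V^{(K)}\times T'$ that dominates $V^{(K)}$. Over a nonempty open set $\{h\ne0\}$ of $V^{(K)}$ lying over $X^\circ$, it is defined by an equation
$$\sum_{k\in P}a_kw'^k=0,$$
where $h$ and the $a_k$ are nonzero regular functions on $V^{(K)}$. The affine span of $P$ is the whole real character space of $T'$, since we are not in case (6.3).

We apply (2.1.1) to $\mathcal C$, with coordinates $y=(z',z_K,w_K^{\pm1})$, and to $G=\sum a_ke^{kz'}$. The terms of $G$ are independent, as we have just seen. Condition (a) follows from (6.4.1).

For (b), consider the common kernel on $V^{(K)}$ of the algebraic forms $d(kz)-dw^k/w^k$, $k\in K$. It is nonzero and injects into the tangent space of $X$. If it had dimension two generically, $V^{(K)}$ would contain an open piece of a translate of the graph of $e^{z_K}$, contrary to (1.1.2). So it is a rational line field. It is tangent to $\mathcal C$, and it has a generator $D$ with $Dz'_1=1$.

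Thus $G$ has a zero on $\mathcal C$ at which $h\ne0$. This is an exponential point of $V$ over $X^\circ$, and the theorem is proved. ∎
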